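\documentclass[a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\par\noindent\textit{#1.} }{\ \rule{0.5em}{0.5em}\par\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
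\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title{Planar exterior Navier--Stokes flows\\ with nonzero net force}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study stationary Navier--Stokes flow outside a bounded obstacle in the plane,
with the fluid at rest at infinity. For an open and dense set of smooth
obstacles we construct solutions with nonzero net force for an open set of
boundary data of zero flux. No symmetry is assumed. The solutions decay like
$|\bx|^{-1/3}$ in a wake of width $|\bx|^{2/3}$ and like $|\bx|^{-2/3}$
elsewhere, with the explicit asymptote predicted by Guillod and Wittwer.
\end{abstract}
\tableofcontents

\section{Introduction}

Let $B\subset\R^2$ be an \emph{obstacle}, by which we mean the interior of a
smooth Jordan curve, and let $\Omega=\R^2\setminus\overline B$. We are concerned
with the system
\begin{equation}\label{NS}
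\Delta\bu-\nabla p=\bu\cdot\nabla\bu,\qquad \operatorname{div}\bu=0
\qquad\text{in }\Omega,
\end{equation}
subject to
\begin{equation}\label{BC}
\bu|_{\partial B}=\bu^*,\qquad\lim_{|\bx|\to\infty}\bu(\bx)=0,
\end{equation}
for data of zero flux,
\begin{equation}\label{flux}
\int_{\partial B}\bu^*\cdot\bn\dd\sigma=0 .
\end{equation}
With $\bn$ pointing out of $B$, the net force exerted on the fluid is
\[
\bF=\int_{\partial B}\bigl(\bu\otimes\bu+pI-\nabla\bu-\nabla\bu^T\bigr)\bn\dd\sigma .
\]
A solution of the Stokes system can vanish at infinity only if $\bF=0$; this is
the Stokes paradox. For \eqref{NS} the same conclusion holds as soon as
$\bu=o(|\bx|^{-1/2})$, see \eqref{force} below. A flow with $\bF\neq0$ therefore
has an unbounded local Reynolds number $|\bx||\bu|$, and is not a perturbation
of a Stokes flow or of a scale invariant flow. The purpose of this paper is to
construct such flows for an open set of boundary data.

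\medskip

We first recall what is known. Leray's method \cite{Leray} gives a solution of
\eqref{NS} with finite Dirichlet integral and trace $\bu^*$. Korobkov, Pileckas
and Russo \cite{KPR} proved that it has a limit at infinity, but the method does
not determine this limit. In two neighboring problems, solutions with nonzero
force are understood for small data:
\begin{itemize}
\item in three dimensions they are asymptotic to a Landau solution \cite{KS};
\item in the plane, with a nonzero velocity at infinity, they are described by
the Oseen fundamental solution \cite{FS}.
\end{itemize}
For \eqref{NS}--\eqref{flux} the published constructions that we know of all
give $\bF=0$:
\begin{itemize}
\item Solutions exist when the problem has two orthogonal axes of symmetry
\cite{Galdi,PR}.
\item Hillairet and Wittwer \cite{HW} obtained an open set of data without
symmetry. Their obstacle is the unit disk, their data are close to
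$\mu\mathbf e_\theta$ with $|\mu|>\sqrt{48}$, and their solutions decay like
$|\bx|^{-1}$. Related constructions with nonzero flux are given in
\cite{GH,Higaki,LP}.
\item In the whole plane, Guillod, Korobkov and Ren \cite{GKR} found solutions
vanishing at infinity for every compactly supported body force of zero mean.
\end{itemize}

For $\bF\ne0$, Guillod and Wittwer \cite{GW} (see also \cite{Guillod}) proposed
an asymptote on the basis of a formal expansion and of numerical simulations. It
consists of the plane jet of Schlichting and Bickley \cite{Bickley,Schlichting}
and of the potential flow entrained by this jet. To our knowledge, it has not
been proved that there are solutions with this asymptote. To write it down,
identify $\bx$ and $\bF$ with complex numbers $z$ and $F$, and let
\[
Z=X+iY=\Bigl(\frac9{16}\overline F z\Bigr)^{1/3},\qquad|\arg Z|\le\frac\pi3,
\]
\begin{equation}\label{Psi}
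\Psi=(2X+\sqrt3)\tanh Y+\frac{\sqrt3\,Y}{\cosh^2Y}-\frac{2}{\sqrt3}\,Y
-\frac{3\sqrt3}{\pi}\arg Z,\qquad
\bu_{\bF}=(\partial_y\Psi,-\partial_x\Psi).
\end{equation}
The jump of $\bu_\bF$ across the half-line opposite to $\bF$ is exponentially
small in $|Z|$.

We give the set of obstacles the $C^\infty$ topology of their boundaries. Our
result is the following.

\begin{theorem}\label{thm_main}
There is a constant $R_*$ with the following property. Let $\bF_0\neq0$. Among
the obstacles containing the disk $\{|\bx|\le R_*/|\bF_0|\}$ there is an open
and dense set $\mathcal O$ such that, for each $B\in\mathcal O$, there is a
nonempty set $\mathcal V$ of smooth data satisfying \eqref{flux}, open among
such data for the norm of $H^{5/2}(\partial B)$, for which the following holds.
For every $\bu^*\in\mathcal V$, problem \eqref{NS}, \eqref{BC} has a smooth
solution with $\nabla\bu\in L^2(\Omega)$ and net force $\bF\neq0$, and
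\begin{equation}\label{asym}
\bu-\bu_\bF\in L^2(\Omega),\qquad
\lim_{|\bx|\to\infty}|\bx|^{2/3}\,|\bu(\bx)-\bu_\bF(\bx)|=0 .
\end{equation}
The force depends continuously on $\bu^*\in\mathcal V$ and takes the value
$\bF_0$.
\end{theorem}

\begin{remark}
In polar coordinates with $\theta\in[-\pi,\pi]$ measured from $\bF$, and with
$\alpha=(9|\bF|/16)^{1/3}$,
\begin{equation}\label{leading}
\bu=\frac{2\alpha^2}{3r^{1/3}}\,
\frac{\mathbf e_r}{\cosh^2\bigl(\alpha r^{1/3}\sin(\theta/3)\bigr)}+O(r^{-2/3}),
\end{equation}
and \eqref{asym} also identifies the term of order $r^{-2/3}$. After a
translation, any obstacle contains the disk of the theorem if $|\bF_0|$ is
large. Hence an open set of such data exists for an open and dense set of
obstacles of all sizes.
\end{remark}

\begin{remark}
We do not settle the solvability of \eqref{NS}--\eqref{flux} for arbitrary data,
or for all small data. The data in $\mathcal V$ are near the trace of a
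developed jet, and we have no smallness bound on their Reynolds number. We also
do not decide whether a given obstacle, such as a disk, belongs to $\mathcal O$,
or whether every solution with $\bF\ne0$ satisfies \eqref{asym}.
\end{remark}

The proof of Theorem \ref{thm_main} rests on a Fredholm theory for the
linearization at $\bu_\bF$. In the variables $(X,Y)$ the jet has unit width, and
the linearized operator contains a term with the unbounded coefficient $X$. We
use three facts. First, there is a multiplier, regular at the inflection points
of the jet, against which this term is a total derivative. It gives a
G{\aa}rding inequality that is uniform in the Reynolds number. Second, suitable
moments across the jet, built from Legendre polynomials, satisfy scalar
differential equations in $X$. Third, the sideways displacement of the jet, which
these moments do not see, is controlled by the conservation of the vorticity
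flux. The index turns out to be at least $-3$, and three parameters are
available: the two components of $\bF$ and the additive constant in the stream
function. A possible cokernel is then removed by deforming the obstacle.

The coordinates and the approximate solution come from \cite{GW,Guillod}. The
multiplier is of the kind used in Arnold's stability theory \cite{Arnold} and,
for the Prandtl equation, by Masmoudi and Wong \cite{MW}. The positivity of the
Rayleigh operator is also a basic tool for stationary boundary layers along a
wall \cite{GI,IM}. The deformation argument follows the ideas of \cite{OZ,ST}.

\section{Conformal formulation}

The equations are invariant under $\psi(z)\mapsto\psi(cz)$, $c\in\mathbb C\setminus\{0\}$,
where $\psi$ is the stream function, and this map multiplies $F$ by
$\overline c$. We may thus assume that $F_0=16/3$, and from now on
$Z=(3z)^{1/3}$. This identifies the punctured plane with the sector
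$|Y|\le\sqrt3X$, whose two sides are glued along a \emph{seam}. Unless stated
otherwise, $\nabla$, $\Delta$ and integrals refer to the flat metric
$\mathrm dX^2+\mathrm dY^2$, which is smooth across the seam. The sections
$\{X=\mathrm{const}\}$ are closed curves, and $\int\cdot\dd Y$ is the integral
over a section. Subscripts $X$, $Y$ denote derivatives.

Let $m=|Z|^4$ be the conformal factor and $\nabla^\perp=(\partial_Y,-\partial_X)$.
We set
\[
\omega=\frac{\Delta\psi}{m},\qquad
\mathbf j(\psi)=\omega\nabla^\perp\psi-\nabla\omega,\qquad
\cN(\psi)=-m\operatorname{div}\mathbf j(\psi).
\]
In the original variables, with $\bu=(\psi_y,-\psi_x)$, the function
$m^{-2}\cN(\psi)$ equals $\Delta\omega-\bu\cdot\nabla\omega$, and
$\Delta\bu-\bu\cdot\nabla\bu+\nabla|\bu|^2/2$ is the field
$\omega\bu-\nabla\omega$ turned by a right angle. Hence $\bu$ solves \eqref{NS}
with a single valued pressure if and only if $\cN(\psi)=0$ and the flux of
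$\mathbf j(\psi)$ through one closed curve around $B$ vanishes.

\paragraph{Notation.}
We write
\[
t=\tanh Y,\quad U=1-t^2,\quad b=\tfrac2{\sqrt3},\quad f=2t,\quad
g=\sqrt3\,(t+YU)-bY .
\]
Then $\int_\R U=2$, $\int_\R U^2=4/3$, and differentiation gives
\begin{equation}\label{ode}
U''=(4-6U)U,\qquad f'''+ff''+f'^2=0,\qquad g'''+fg''+3f'g'=0 .
\end{equation}
We fix an even cutoff $\rho_0$, equal to $1$ on $[-1,1]$ and to $0$ outside
$(-3/2,3/2)$, and write $\rho=\rho_0(Y/X)$.

\medskip

We have $\Psi=Xf+g-\frac{3\sqrt3}\pi\arg Z$. For $|Y|\ge X$ this function is
exponentially close to
$\Psi_\infty=(2X+\sqrt3)\operatorname{sgn}Y-bY-\frac{3\sqrt3}\pi\arg Z$. The
latter is odd in $Y$ and vanishes on the seam, so it is harmonic across the
seam. Our approximate solution is the smooth function
\[
\psi_0=\rho\Psi+(1-\rho)\Psi_\infty .
\]
For $|Y|\le X$ we have $\Delta\psi_0=Xf''+g''$. With $\omega_0=\Delta\psi_0/m$
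and $\epsilon=X^{-1}e^{-3|Y|/2}$ we find, on the whole sector and for $X\geq1$,
\begin{equation}\label{coeff}
\begin{gathered}
\psi_{0,X}=f+O(|Y|X^{-2}),\qquad \psi_{0,Y}=Xf'+g'+O(X^{-1}),\\
m\omega_{0,X}=-3f''-4g''/X+O(\epsilon/X),\qquad
m\omega_{0,Y}=Xf'''+g'''+O(\epsilon),\\
m\Delta\omega_0=Xf''''+g''''+O(\epsilon).
\end{gathered}
\end{equation}
The terms of order $X$ and of order $1$ in $\cN(\psi_0)$ are the derivatives of
the last two expressions in \eqref{ode}. Therefore
\begin{equation}\label{residual}
\cN(\psi_0)=O\bigl(X^{-1}e^{-3|Y|/2}\bigr),\qquad\cN(\psi_0)\text{ is odd in }Y .
\end{equation}

For a perturbation $\phi$ we always write $w=\Delta\phi$. We have
\[
\cN(\psi_0+\phi)=\cN(\psi_0)+\cL\phi+\cQ(\phi,\phi),\qquad
\cQ(\phi,\phi)=-m\operatorname{div}\Bigl(\frac wm\nabla^\perp\phi\Bigr),
\]
with $\cQ$ symmetric and bilinear, and $\cL\phi=-m\operatorname{div}\mathbf j'\phi$,
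where
\[
\mathbf j'\phi=\frac wm\nabla^\perp\psi_0+\omega_0\nabla^\perp\phi-\nabla\frac wm .
\]
Inserting \eqref{coeff} gives
\begin{equation}\label{L}
\cL\phi=\cP\phi+\partial_X\bigl(w_X-g'w+g'''\phi\bigr)-X\rho\,\partial_X\cR\phi+\cE\phi,
\end{equation}
where
\[
\cP\phi=w_{YY}+2tw_Y+8Uw+6U'\phi_Y,\qquad\cR\phi=2(Uw-U''\phi),
\]
\[
|\cE\phi|\le\frac CX\bigl(|w|+|\nabla w|+e^{-3|Y|/2}|\nabla\phi|\bigr).
\]

\section{Functional framework and main result}

Let $B$ be an obstacle containing the origin, and fix $R_0\ge2$ with
$\overline B\subset\{X<R_0-1\}$. We denote by $\|\cdot\|$ the $L^2$ norm, in one
or two variables. Local spaces and compact supports are understood relative to
$\overline\Omega$.

\begin{definition}
We set
\[
[\phi]^2=\int_\Omega U\phi^2,\qquad
\|\phi\|_\cX^2=[\phi]^2+\sum_{j=1}^3\|\nabla^j\phi\|^2
+\int_\Omega\frac{w^2+|\nabla w|^2}{U},
\]
and let $\cX$ be the space of functions of finite norm with
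$\phi=\partial_\bn\phi=0$ on $\partial B$. For a function $G$ on $\Omega$ and
$X>R_0$ we set
\[
J_G(X)=X^3\int_X^\infty\!\!\int\frac Gm\dd Y\dd X',\qquad
\|J\|_{-2}=\sup\Bigl\{\int J\eta:\ \eta\in C_c^\infty(R_0,\infty),\ \|\eta''\|\le1\Bigr\},
\]
and let $\cY$ be the space of functions $G$ for which
\[
\|G\|_\cY=\|G\cosh Y\|+\|J_G\|_{-2}<\infty .
\]
Finally, $\cD=\{\phi\in\cX:\cL\phi\in\cY\}$, with the graph norm.
\end{definition}

These are Banach spaces, and $\cY$ contains all compactly supported $L^2$
functions. We shall use the following elementary properties.
\begin{enumerate}
\item By Hardy's inequality, on each section with $X\geq R_0$,
\begin{equation}\label{hardy}
\int\frac{\phi^2}{1+Y^2}\dd Y\le C\int(U\phi^2+\phi_Y^2)\dd Y .
\end{equation}
\item If $\|\phi\|_\cX<\infty$, then $\nabla\phi$ tends to zero at infinity, and
by the Sobolev and trace inequalities
\begin{equation}\label{sup}
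\sup|\nabla\phi|^2+\sup_{X\ge R_0}\int|\nabla\phi|^2\dd Y\le C\|\phi\|_\cX^2 .
\end{equation}
\item Hardy's inequality gives $\|J_G\|\le C\|G\cosh Y\|$ and
$\|\eta'/X\|+\|\eta/X^2\|\le C\|\eta''\|$, whence
\begin{equation}\label{dual}
\|e_2''+X^{-1}e_1'+X^{-2}e_0\|_{-2}\le C(\|e_0\|+\|e_1\|+\|e_2\|).
\end{equation}
Conversely, if $\|J\|_{-2}<\infty$, then $J=e''$ with $e\in L^2$.
\item Since $\cL$ equals $\Delta^2$ up to terms of lower order, $\cD$ embeds
continuously in $H^4_{loc}$.
\end{enumerate}

The next three lemmas are proved in Section \ref{sec_lemmas}. The last one is the
core of the paper.

\begin{lemma}\label{lem_dense}
Compactly supported functions are dense in $\cY$.
\end{lemma}

\begin{lemma}\label{lem_Q}
We have $\|\cQ(\phi_1,\phi_2)\|_\cY\le C\|\phi_1\|_\cX\|\phi_2\|_\cX$, whatever the
boundary values of $\phi_1$ and $\phi_2$. If $\|\phi_1\|_\cX<\infty$, the map
$\cQ(\phi_1,\cdot)\colon\cD\to\cY$ is compact.
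\end{lemma}

\begin{lemma}\label{lem_L}
The operator $\cL\colon\cD\to\cY$ is Fredholm, of index at least $-3$.
\end{lemma}

In terms of the stream function, the result to be proved reads as follows.

\begin{theorem}\label{thm_tech}
There are $R_1>0$ and an open and dense set of obstacles containing
$\{|z|\le R_1\}$ such that each of them admits a smooth datum $\bu_1^*$ of zero
flux with the following property. If $\bu^*$ is smooth, satisfies \eqref{flux}
and is close enough to $\bu_1^*$ in $H^{5/2}(\partial B)$, then there is a smooth
solution of $\cN(\psi)=0$ in $\Omega$ with $(\psi_y,-\psi_x)=\bu^*$ on
$\partial B$ and
\begin{equation}\label{form}
\psi(z)=k+(\psi_0+\phi)(cz)\quad\text{for large }|z|,\qquad\|\phi\|_\cX<\infty .
\end{equation}
Here $k\in\R$, and $c\in\mathbb C$ depends continuously on $\bu^*$, with $c=1$
for $\bu^*=\bu_1^*$.
\end{theorem}

We first deduce Theorem \ref{thm_main}, with $R_*=16R_1/3$.

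\medskip

\begin{proof}[Proof of Theorem \ref{thm_main}]
What remains to be checked concerns large $|z|$ only. By invariance it suffices to
treat $\psi=\psi_0+\phi$ and to show that its force is $(16/3,0)$. The force of
\eqref{form} is then $16\overline c/3$.

The flux of $\mathbf j(\psi)$ through a section does not depend on $X$. The
contribution of $\mathbf j(\psi_0)$ vanishes by parity. By \eqref{coeff} and
\eqref{sup} the other contributions belong to $L^2(\mathrm dX)$. Hence the flux is
zero, and there is a pressure for which \eqref{NS} holds.

The Dirichlet integral of $\phi$ is conformally invariant, and the modulus of the
velocity associated with $\phi$ is $|Z|^{-2}|\nabla\phi|=o(|z|^{-2/3})$. This
gives \eqref{asym} and \eqref{leading} with $(16/3,0)$ in place of $\bF$.
Moreover, the velocity gradient is bounded by
$CX^{-4}(|\nabla^2\psi|+X^{-1}|\nabla\psi|)$, which is square integrable for the
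measure $\mathrm d\bx=m\dd X\dd Y$.

To compute the force we return to the original variables. Let $\mathbf v$ be a
smooth, compactly supported, divergence free field equal to a constant
$\mathbf e$ near the origin, and let $\mathbf v_R=\mathbf v(\cdot/R)$. For large
$R$, equation \eqref{NS} gives
\begin{equation}\label{force}
\bF\cdot\mathbf e=-\int_\Omega\bigl(\bu\otimes\bu:\nabla\mathbf v_R
+\bu\cdot\Delta\mathbf v_R\bigr)\dd\bx .
\end{equation}
The second term tends to zero because $\bu$ does. In the first term, the remainder
in \eqref{leading} has squared $L^2$ norm $O(R^{2/3})$ on the support of
$\nabla\mathbf v_R$, and the main part $2U|Z|^{-1}\mathbf e_r$ has squared norm
$O(R)$. So only the main part contributes in the limit. It concentrates in angle
at $\theta=0$, and the integral of its square over $\{|\bx|=r\}$ tends to
$4\int U^2=16/3$. Therefore
$\bF\cdot\mathbf e=-\frac{16}3\int_0^\infty\partial_xv_1(x,0)\dd x=\frac{16}3e_1$.
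\end{proof}

\section{Proof of Theorem \ref{thm_tech}}

We construct one exact solution near infinity, show that the linearization at this
solution is onto for generic obstacles, and apply the implicit function theorem.

\medskip

Take first for $B$ the unit disk. By Lemmas \ref{lem_dense} and \ref{lem_L}, the
range of $\cL$ has a finite dimensional complement $E_0$ made of compactly
supported functions. The smooth map
$(\phi,G)\mapsto\cL\phi+\cQ(\phi,\phi)+G$ from $\cD\times E_0$ to $\cY$ has a
surjective differential at the origin, so its image contains a neighborhood of
zero. By \eqref{residual}, the function $G_R=-\mathbf 1_{X>R}\,\cN(\psi_0)$
satisfies $J_{G_R}=0$ and $\|G_R\|_\cY\le CR^{-1/2}$. It lies in this image for
large $R$. We obtain $\phi_1\in\cX$ and $R_1>1$ such that
\[
\psi_1=\psi_0+\phi_1\quad\text{satisfies}\quad\cN(\psi_1)=0\quad\text{for }|z|>R_1 .
\]
By elliptic regularity, $\psi_1$ is real analytic there.

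From now on $B$ is any obstacle containing $\{|z|\le R_1\}$. By Lemmas
\ref{lem_Q} and \ref{lem_L}, the linearization
$\cL_1=\cL+2\cQ(\phi_1,\cdot)$ at $\psi_1$ is Fredholm from $\cD$ to $\cY$, of
index at least $-3$. By invariance it annihilates the functions $1$,
$r\partial_r\psi_1$ and $\partial_\theta\psi_1$. Let $\beta_\infty$ be a smooth
function which vanishes near $\overline B$ and equals $1$ near infinity, and let
$E$ be the span of these three functions multiplied by $\beta_\infty$. The elements
of $\cL_1E$ have compact support. For fixed $Y$ and $X\to\infty$,
\[
r\partial_r\psi_1=\tfrac23X(t+YU)+o(X),\qquad
\partial_\theta\psi_1=\tfrac23X^2U+O(X),
\]
whereas elements of $\cX$ tend to zero. Hence $\dim E=3$, $E\cap\cD=\{0\}$, and
\[
\cA_B=\cL_1\colon\cD\oplus E\to\cY
\]
is Fredholm of nonnegative index.

\begin{proposition}\label{prop_generic}
The obstacles $B\supset\{|z|\le R_1\}$ for which $\cA_B$ is onto form an open and
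dense set.
\end{proposition}

\begin{proof}
In this proof we use the original variables. There, $m^{-2}\cL_1$ equals
$\Delta^2$ up to terms of lower order, and its coefficients are analytic near
$\overline\Omega$. Nearby obstacles are images of $B$ under diffeomorphisms which
are close to the identity and differ from it only near $\partial B$. Pulling back
by them, we obtain a norm continuous family of operators between fixed spaces.
This proves openness. The dimension of the cokernel is upper semicontinuous and the
index is locally constant. If density fails, there is thus a nonempty open set
$\mathcal W$ of obstacles on which the kernel and the cokernel have constant
positive dimensions.

Let $B\in\mathcal W$, and let $K_B\subset\cD\oplus E$ and $K_B^*\subset\cY^*$ be
the kernels of $\cA_B$ and of its adjoint. On compactly supported $G$, an element
$\xi\in K_B^*$ acts as $\int\xi\,m^{-2}G\dd\bx$ for some function
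$\xi\in L^2_{loc}$, which determines it by Lemma \ref{lem_dense}. This function is
a very weak solution of the adjoint Dirichlet problem. It is therefore smooth up to
$\partial B$, with $\xi=\partial_\bn\xi=0$ there.

Let $\Xi_s$ be the flow of a smooth vector field $V$ supported near $\partial B$,
and let $B_s=\Xi_s(B)$. Since the dimensions are constant, any $\phi\in K_B$
extends to a family $\phi_s\in K_{B_s}$ such that $\phi_s\circ\Xi_s$ is
differentiable in $s$. This holds in $\cD\oplus E$ and, by elliptic regularity,
in every $C^j_{loc}$. The derivative
\[
\dot\phi=\frac{\mathrm d}{\mathrm ds}\Big|_{s=0}(\phi_s\circ\Xi_s)-V\cdot\nabla\phi
\]
satisfies $\cL_1\dot\phi=0$, so $\cL_1(V\cdot\nabla\phi)$ is in the range of
$\cA_B$. On $\partial B$, the function $V\cdot\nabla\phi$ vanishes and has normal
derivative $(V\cdot\bn)\Delta\phi$. Green's formula then gives
$\int_{\partial B}(V\cdot\bn)\Delta\phi\,\Delta\xi=0$ for $\xi\in K_B^*$. As $V$
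is arbitrary,
\begin{equation}\label{hadamard}
\Delta\phi\,\Delta\xi=0\quad\text{on }\partial B,\qquad
\phi\in K_B,\quad\xi\in K_B^*,\quad B\in\mathcal W .
\end{equation}

We claim that there is no $B\in\mathcal W$ and no open set $O$ meeting
$\partial B$ such that $\Delta\phi=0$ on $\partial B'\cap O$ for all $B'$ near $B$
and all $\phi\in K_{B'}$. Otherwise take $\phi\in K_B$ and $V$ supported in $O$.
Then $V\cdot\nabla\phi$ has zero Dirichlet data, so that $\dot\phi\in K_B$ and
$\Delta\dot\phi=0$ on $\partial B\cap O$. Differentiating the identity
$(\Delta\phi_s)\circ\Xi_s=0$ on this set, we get
$(V\cdot\bn)\partial_\bn\Delta\phi=0$. All four Cauchy data of $\phi$ thus vanish
on an arc. By Holmgren's theorem and analyticity $\phi=0$, which contradicts
$K_B\ne\{0\}$.

The same claim holds for $K^*$, with the same proof. We only have to check that
$\dot\xi$, defined like $\dot\phi$, belongs to $K_B^*$. It solves the adjoint
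equation with zero Dirichlet data, so it annihilates $\cL_1\varphi$ for compactly
supported $\varphi\in\cD$. It also does so for $\varphi\in\cD\oplus E$ vanishing
near $\partial B$ and near the support of $V$, because each $\xi_s$ does. Every
element of $\cD\oplus E$ is the sum of two such functions.

By the first claim there are $B\in\mathcal W$ and $\phi\in K_B$ with
$\Delta\phi\ne0$ at some point of $\partial B$. By continuity, this point has a
neighborhood $O$ such that, for all $B'$ near $B$, the Laplacian of some element of
$K_{B'}$ has no zero on $\partial B'\cap O$. Then \eqref{hadamard} contradicts the
second claim.
\end{proof}

Let $\cA_B$ be onto, and let $\bu_1^*$ be the trace of the velocity of $\psi_1$.
Every $\mathbf h\in H^{5/2}(\partial B)$ of zero flux is the trace of the velocity
of a stream function $\Lambda\mathbf h\in H^4$, which depends linearly and
continuously on $\mathbf h$ and is supported in a fixed small neighborhood of
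$\partial B$ where $\beta_\infty=0$. For $c$ close to $1$, the map
$\Theta_c(z)=z+(c-1)\beta_\infty(z)z$ is a diffeomorphism of $\overline\Omega$. We
set
\[
\psi=(\psi_1+\phi)\circ\Theta_c+k\beta_\infty+\Lambda\mathbf h,\qquad
\Phi(\phi,c,k,\mathbf h)=m^2|c|^{-4}\bigl(m^{-2}\cN(\psi)\bigr)\circ\Theta_c^{-1}.
\]
This is a differential expression in $\phi$ and $\Lambda\mathbf h$ whose
coefficients depend smoothly on $(c,k)$. Outside a fixed compact set it equals
$\cL_1\phi+\cQ(\phi,\phi)$. Hence $\Phi$ is a $C^1$ map with values in $\cY$ for
$\phi\in\cD$. It vanishes at $(0,1,0,0)$, where its differential with respect to
$(\phi,c,k)$ is $\cA_B$. After restriction to a complement of the kernel, the
implicit function theorem gives a solution of $\Phi=0$ which depends continuously
on small $\mathbf h=\bu^*-\bu_1^*$. The function $\psi$ is smooth if $\bu^*$ is.
This proves Theorem \ref{thm_tech}.

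\section{Proof of main lemmas}\label{sec_lemmas}

Lemmas \ref{lem_dense} and \ref{lem_Q} are short. The rest of the section is
devoted to Lemma \ref{lem_L}.

\medskip

\begin{proof}[Proof of Lemma \ref{lem_dense}]
Let $\rho_R=\rho_0(X/R)$, and let $\sigma\in C_c^\infty(-1,1)$ have integral one.
Given $G\in\cY$, set $G_R=\rho_RG-\rho_R'J_G\,mX^{-3}\sigma(Y)$. Then
$J_{G_R}=\rho_RJ_G$. Since $J_G\in L^2$ and $|X\rho_R'|\le C$, we have
$\|(G_R-G)\cosh Y\|\to0$. Writing $J_G=e''$, we have
$\rho_RJ_G=(\rho_Re)''-2(\rho_R'e)'+\rho_R''e$, and \eqref{dual} gives
$\|J_{G_R}-J_G\|_{-2}\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_Q}]
Let $G=\cQ(\phi,\phi)$. Since $|G|\le C|\nabla\phi|(|w|+|\nabla w|)$, the bound for
$\|G\cosh Y\|$ follows from \eqref{sup}. By the divergence theorem,
\[
J_G=X^3\int\frac{w\phi_Y}{m}\dd Y=\frac1X\int\rho\,w\phi_Y\dd Y
+O\Bigl(X^{-3}\int Y^2|w||\nabla\phi|\dd Y\Bigr).
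\]
From $w\phi_Y=(\phi_X\phi_Y)_X+\frac12(\phi_Y^2-\phi_X^2)_Y$ we get
\[
\int\rho\,w\phi_Y\dd Y=\frac{\mathrm d}{\mathrm dX}\int\rho\,\phi_X\phi_Y\dd Y
+O\Bigl(X^{-1}\int|\nabla\phi|^2\dd Y\Bigr).
\]
By \eqref{sup}, the function $\int|\nabla\phi|^2\dd Y$ has $L^2$ norm at most
$C\|\phi\|_\cX^2$, and \eqref{dual} gives the bound for $J_G$. The same formulas
hold in polarized form. In each of the resulting $L^2$ norms, the contribution of
$\{X>R\}$ is at most $o(1)\|\phi_2\|_\cX$ as $R\to\infty$, for fixed $\phi_1$. The
contribution of $\{X<R\}$ involves only a local $H^3$ norm of $\phi_2$. Compactness
follows, since $\cD\subset H^4_{loc}$.
\end{proof}

\subsection{Proof of Lemma \ref{lem_L}}

To estimate the index, we compare $\cL$ with operators on bounded domains. These
contain a restoring force which holds the jet in place, followed by a layer in
which perturbations are damped.

Let $\delta$ be a small absolute constant and $N$ a large one, both chosen below,
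and let $M=3(N+1)^{1/\delta}$. Let $\beta$ be smooth and nondecreasing, with
$\beta=0$ on $(-\infty,0]$ and $\beta=1$ on $[1,\infty)$. Let $\kappa_0$ be smooth
and concave on $[0,\infty)$, with $\kappa_0(0)=0$ and $\kappa_0=1$ on
$[1,\infty)$. For large $L$ we define three functions of $X$:
\[
\kappa=\beta(X-R_0)\,\kappa_0\Bigl(\frac XL\Bigr),\quad
\nu=\min\Bigl\{N,\Bigl(\Bigl(\frac X{3L}\Bigr)^\delta-1\Bigr)_+\Bigr\},\quad
\tau=1-\beta\Bigl(\frac X{ML}-4\Bigr).
\]
Thus $\nu=0$ for $X\le3L$, $\nu=N$ for $X\ge ML$, and $|X\nu'|\le\delta(1+\nu)$.
Let $\Omega_L=\Omega\cap\{X<6ML\}$, with the corner on the seam rounded off inside
$\{|Y|>3X/2\}$ in a convex and scale invariant way. For $X>R_0$ we set
\[
\tilde\phi=\rho\phi,\qquad d(X)=\int U\tilde\phi\dd Y,\qquad
\phi^\perp=\tilde\phi-\tfrac34\,d\,U,\qquad
\cR_\kappa\phi=\cR\phi-\kappa d\,U^2 .
\]
We regard $\tilde\phi$ and $\phi^\perp$ as functions of $Y\in\R$, so that
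$\int U\phi^\perp\dd Y=0$. The function $d$ measures the displacement of the jet.
The truncated operator is
\[
\cL_L\phi=\cL\phi+m\,\partial_X\bigl(X^{-3}\kappa d\,\rho\,U^2\bigr)
+\bigl((1-\tau)X\rho\,\partial_X-\nu\bigr)\cR_\kappa\phi .
\]
With $T=\tau X\partial_X$, formula \eqref{L} becomes
\begin{equation}\label{LL}
\cL_L\phi=\cP\phi-3\kappa d\,U^2+\partial_X\bigl(w_X-g'w+g'''\phi\bigr)
-(\rho T+\nu)\cR_\kappa\phi+\cE_L\phi,
\end{equation}
where $|\cE_L\phi|\le|\cE\phi|+CX^{-1}(|d|+|d'|)U$. We impose
\begin{equation}\label{bcL}
\phi=\partial_\bn\phi=0\ \text{ on }\partial B,\qquad
\phi=w=0\ \text{ on the outer boundary of }\Omega_L .
\end{equation}
With these conditions, $\cL_L\colon H^4(\Omega_L)\to L^2(\Omega_L)$ is a compact
perturbation of $\Delta^2$, and has index zero.

Next we introduce the linearized flux
\[
J(X)=X^3\int(\mathbf j'\phi)_1\dd Y-\kappa d\int\rho\,U^2\dd Y,
\]
where the index $1$ denotes the $X$ component. It satisfies
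\begin{equation}\label{conservation}
(X^{-3}J)'=-\int\frac{\cL_L\phi}{m}\dd Y\qquad\text{for }R_0<X<3L .
\end{equation}
Let $P_n$ be the Legendre polynomials. We define functions $\chi_n(Y)$ and numbers
$s_n$ by $\chi_{-1}=1$, $s_{-1}=3$, and
\[
\chi_n'=P_n(t),\qquad\int_\R\chi_nU^2\dd Y=0,\qquad s_n=1-\frac{n(n+1)}2
\qquad(n\ge0).
\]
The moments mentioned in the introduction are
\[
\mu_n(X)=\int\rho\,\chi_n\cR_\kappa\phi\dd Y .
\]
Let $\cD_L$ be the space of $\phi\in H^4(\Omega_L)$ which satisfy \eqref{bcL} and
the three conditions
\begin{equation}\label{three}
J(L)=0,\qquad\int_L^{2L}\mu_0\dd X=\int_L^{2L}\mu_1\dd X=0 .
\end{equation}
We allow $L=\infty$, in which case $\kappa=\nu=0$, $\tau=1$, $\cL_\infty=\cL$ and
$\cD_\infty=\cD$. Norms are taken over $\Omega_L$.

\begin{proposition}\label{prop_key}
If $N$ is large enough, there are no sequences $L_j\to\infty$ (the value $\infty$
being allowed) and $\phi_j\in\cD_{L_j}$ such that $\|\phi_j\|_\cX=1$, $\phi_j\to0$
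in $H^3_{loc}$, and $G_j=\cL_{L_j}\phi_j$ is supported in $\{X\le L_j\}$ and tends
to zero in $\cY$.
\end{proposition}

We postpone the proof and deduce Lemma \ref{lem_L}. Suppose that $\phi_j$ is
bounded in $\cD$ and that $\cL\phi_j$ converges. A subsequence converges in
$H^3_{loc}$ to some $\phi\in\cD$. By Proposition \ref{prop_key} with $L_j=\infty$,
applied to $\phi_j-\phi$, it converges in $\cD$. Hence $\cL$ has closed range and
a kernel of finite dimension $n$.

Choose $n$ test functions in $C_c^\infty(\Omega)$ such that no nonzero element of
the kernel is orthogonal to all of them. Let $\cD_L'$ be the subspace of $\cD_L$
orthogonal to these functions. For large $L$, and with $C$ independent of $L$,
\begin{equation}\label{uniform}
\|\phi\|_\cX\le C\|\cL_L\phi\|_\cY\qquad\text{if }\phi\in\cD_L'
\text{ and }\operatorname{supp}\cL_L\phi\subset\{X\le L\}.
\end{equation}
Indeed, a normalized sequence of counterexamples would have a subsequence
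converging in $H^3_{loc}$ to an element of the kernel of $\cL$. This element is
zero by orthogonality, which contradicts Proposition \ref{prop_key}. In particular
$\cL_L$ is injective on $\cD_L'$. As $\cL_L$ has index zero under \eqref{bcL}, the
space $\cL_L\cD_L'$ has codimension at most $n+3$ in $L^2(\Omega_L)$.

Suppose that the range of $\cL$ had codimension greater than $n+3$. By Lemma
\ref{lem_dense} there would be a space $S$ of compactly supported functions, of
dimension $n+4$, which meets this range only at zero. For each large $L$ there is
$\phi_L\in\cD_L'$ such that $\cL_L\phi_L$ is a unit vector of $S$. By
\eqref{uniform}, a subsequence converges locally to some $\phi\in\cX$, and
$\cL\phi$ is a unit vector of $S$. This contradiction proves Lemma \ref{lem_L}.

\subsection{Auxiliary inequalities}

All constants in this subsection are independent of $L$ and $N$. Let $\phi$ have
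finite norm on $\Omega_L$ and satisfy \eqref{bcL}. Integration by parts gives
$\|\nabla\phi\|^2=-\int\phi w$ and $\|w\|^2=-\int\nabla\phi\cdot\nabla w$; for
$L=\infty$ it is justified by \eqref{hardy}. Hence
\begin{equation}\label{interp}
[\phi]+\|\nabla\phi\|+\|w\|\le C[\phi]^{1/4}\|\phi\|_\cX^{3/4}.
\end{equation}
Elliptic regularity on balls of unit size also gives
\begin{equation}\label{norm}
\|\phi\|_\cX^2\le C[\phi]^2+C\int\frac{w^2+|\nabla w|^2}{U}.
\end{equation}

The next lemma concerns the Rayleigh operator with restoring force,
\[
\cH h=-\Delta h+(4-6U)h+\tfrac12U\int_\R Uh\dd Y .
\]
Where $\kappa=1$ and $|Y|<X$, we have $\cR_\kappa\phi=-2U\cH\tilde\phi$.

\begin{lemma}\label{lem_ray}
Let $\Pi=\{X<X_1,\ Y\in\R\}$ and $h\in H^1_0(\Pi)$. Then
$[h]\le C\|\sqrt U\,\cH h\|_{H^{-1}(\Pi)}$.
\end{lemma}

\begin{proof}
The operator $-\partial_Y^2+4-6U$ has essential spectrum $[4,\infty)$ and
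annihilates the positive function $U\in L^2(\R)$. So zero is its lowest eigenvalue,
it is simple, and $\cH$ is coercive on $H_0^1(\Pi)$. Solve $\cH v=Uh$ in this
space. Then $\|v\|_{H^1}\le C[h]$, and therefore
$\|\cosh Y\,(4-\Delta)v\|\le C[h]$. We test with $v\min(\cosh Y,n)^2$ and let
$n\to\infty$. Since $|(\log\cosh)'|\le1<2$, this gives
$\|v\cosh Y\|_{H^1}\le C[h]$. Now
$[h]^2=\langle\sqrt U\cH h,v\cosh Y\rangle$.
\end{proof}

The potential flow outside the jet enters through the following estimate.

\begin{lemma}\label{lem_outer}
Let $\phi$ be as above, and let $\vartheta\in H^1$ have compact support in
$(R_0,3L)$. Then
\[
\Bigl|\int_{\Omega_L}\vartheta(X)\,w\Bigr|
\le C\|\vartheta'\|\,[\phi]^{1/8}\|\phi\|_\cX^{7/8}.
\]
\end{lemma}

\begin{proof}
Extend $\phi$ by zero to $B$. Cut $\Omega_L\cup\overline B$ along the half-line
$Y=0$ and unfold it. This gives a plane sector of opening $2\pi/3$ if $L=\infty$,
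and a bounded convex domain of fixed shape otherwise. Let $v$ be the harmonic
function which equals $\vartheta(X)$ on both banks of the cut and vanishes on the
rest of the boundary, or at infinity.

We use the following result \cite{JK,Kenig}. In a bounded Lipschitz domain with
connected boundary, or above a Lipschitz graph, the solution of the Dirichlet
problem with $H^1$ data has a gradient whose nontangential maximal function is
bounded in $L^2$ of the boundary by $C$ times the $L^2$ norm of the tangential
derivative of the data. The constant is invariant under dilations. Since length on
a straight line is a Carleson measure, it follows that
$\|\nabla v(\cdot,Y)\|_{L^2(\mathrm dX)}\le C\|\vartheta'\|$ for every $Y$,
including $Y=0^\pm$. In particular
$\|v(\cdot,Y)-\vartheta\|_{L^2(\mathrm dX)}\le C|Y|\|\vartheta'\|$. By Green's
formula,
\[
\int vw=-\int\nabla v\cdot\nabla\phi
=\int\phi(X,0)\bigl(v_Y(X,0^+)-v_Y(X,0^-)\bigr)\dd X .
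\]
Hence $|\int\vartheta w|\le C\|\vartheta'\|\bigl(\|\phi(\cdot,0)\|+\|(1+Y^2)w\|\bigr)$.
Finally $\|\phi(\cdot,0)\|^2\le C[\phi]\|\phi\|_\cX$ and
$\|(1+Y^2)w\|^2\le C\|w\|\|\phi\|_\cX$, and we conclude with \eqref{interp}.
\end{proof}

\subsection{Proof of Proposition \ref{prop_key}}

Suppose that such sequences exist. We omit the index $j$, and all limits are taken
as $j\to\infty$ with $N$ fixed. Constants denoted by $C$ do not depend on $N$. We
may assume that the $L_j$ are all finite or all infinite. In the second case,
statements about $\{X\ge L\}$ are void.

We write $\bO_k$ for a function $X^{-k}e(X)$, where $e$ is bounded in $L^2$ and
tends to zero in $L^2_{loc}$. Note that $\bO_1\to0$ in $L^2$, and that
$d,d',d'',d'''$ are $\bO_0$. Consider an integral over $|Y|\ge X$ of $w$ or
$\nabla w$, or of $e^{-|Y|}\nabla^l\phi$ with $l\le3$, with a coefficient of
polynomial growth. It is $\bO_k$ for every $k$. In such integrals we insert or
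remove the cutoff $\rho$ without comment.

We also note that
\begin{equation}\label{JG}
J=J_G\qquad\text{on }(R_0,3L).
\end{equation}
Indeed, $X^{-3}(J-J_G)$ is constant by \eqref{conservation}. The constant vanishes
by \eqref{three} if $L<\infty$, and because $J,J_G\in L^2$ if $L=\infty$.

\medskip\noindent\textbf{Step 1: the G{\aa}rding inequality.} We claim that
\begin{equation}\label{garding}
1\le C[\phi]^{1/4}+C\int\nu U\phi^2+o(1).
\end{equation}
Let $q=w+6U\phi$, so that $\cR_\kappa\phi=U(2q-8\phi-\kappa d\,U)$ by \eqref{ode}.
We multiply \eqref{LL} by $-\zeta q/U$ and integrate, where $\zeta=\beta(X-R_0-1)$.
If $L=\infty$, we include a factor $\rho_0(X/R)$ in $\zeta$ and let $R\to\infty$ at
the end. All terms supported in a fixed bounded set are $o(1)$.

Since $(1/U)'=2t/U$, the principal part gives
\begin{multline*}
-\int\zeta\,(\Delta w+2tw_Y+bw_X)\frac wU\\
=\int\zeta\frac{|\nabla w|^2}{U}
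+\sum_\pm\int\zeta\,\frac{w^2}{U}(X,\pm\sqrt3X)\dd X+o(1),
\end{multline*}
where the integral along the seam comes from $bw_X$. The right side controls
$\int\zeta w^2/U$ as well, as one sees by integrating by parts in $Y$ with
$(\sinh Y\cosh Y)'\ge1/U$.

The term with the large coefficient is
\[
\int\zeta\rho\,q\,T(2q-8\phi-\kappa d\,U).
\]
The vector field $\zeta\rho T$ has compact support away from the seam, and its
gradient is bounded by $C$. Integration by parts therefore bounds
$\int\zeta\rho\,qTq$ by $C\|q\|^2$, then $\int\zeta\rho\,T\phi\,\Delta\phi$ by
$C\|\nabla\phi\|^2$, and $\int\zeta\rho\,U\phi T\phi$ by $C[\phi]^2$. By
\eqref{ode}, $\int\rho\,Uq\dd Y=d''+4d+\bO_2$. So the part containing $d$ is
\[
-\int\zeta\tau X(\kappa d)'(d''+4d)\dd X+o(1)=O(\|d\|^2+\|d'\|^2)+o(1).
\]
By \eqref{interp}, all these contributions are $O([\phi]^{1/4})+o(1)$.

The damping term equals
\[
\int\nu\bigl(2q^2+8|\nabla\phi|^2-48U\phi^2-d\,Uq\bigr)+8\int\nu'\phi\phi_X .
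\]
By \eqref{hardy}, the last integral is at most
$C\delta\int(1+\nu)(|\nabla\phi|^2+U\phi^2)$ in modulus. We fix $\delta$ so small
that the damping term is bounded below by $-C\int\nu U\phi^2-C[\phi]^{1/4}$.

The terms containing $G$ or $\cE_L\phi$ tend to zero. The product of the principal
part with $6\phi$ is $O([\phi]+\|\nabla\phi\|)+o(1)$, after one integration by
parts in $\int\zeta\phi\Delta w$. The other terms of \eqref{LL} are
\[
8Uw+6U'\phi_Y-(g'+b)w_X+g'''\phi_X-3\kappa d\,U^2 .
\]
Their coefficients are $O(e^{-|Y|})$, and they contribute
$O([\phi]+\|\nabla\phi\|+\|w\|)$. With \eqref{interp} and \eqref{norm}, this proves
\eqref{garding}.

\medskip\noindent\textbf{Step 2: the damping layer.} We claim that, for large $N$,
\begin{equation}\label{layer}
[\mathbf 1_{X>2ML}\,\phi]\le C/N+o(1).
\end{equation}
Let $\zeta=\beta(X/(ML)-1)$ and $h=(T+N)(\zeta\tilde\phi)$. Since $\tau=0$ near
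$X=6ML$, we have $h\in H^1_0(\{X<6ML\})$. On the support of $\zeta$, equation
\eqref{LL} reads $(\rho T+N)\cR_\kappa\phi=\Delta w+G'$, with
$\|G'\cosh Y\|\le C$. Hence
\[
\sqrt U\,\zeta\,(T+N)\cH\tilde\phi=-\tfrac12\zeta\rho\cosh Y\,(\Delta w+G'),
\]
up to terms which are supported in $|Y|\ge X$ and tend to zero in $L^2$. The right
side has norm at most $C$ in $H^{-1}$. The difference
$\cH h-\zeta(T+N)\cH\tilde\phi$ involves only $d$ and derivatives of $\tilde\phi$ of
order at most two, with coefficients bounded by $C(1+N/L)$. Lemma \ref{lem_ray}
gives $[h]\le C$. Since
$\int Uh\,\zeta\tilde\phi\ge(N-C)[\zeta\tilde\phi]^2$, we obtain \eqref{layer}.

\medskip\noindent\textbf{Step 3: expansion of the flux.} Let $W=\int w\dd Y$. We
claim that
\begin{equation}\label{Jexp}
\begin{split}
J={}&2d''-\frac{4d}{X^2}-\frac43\kappa d+\int a\,\tilde\phi_{XX}\dd Y
-\frac8{X^2}\int(YU)'\phi^\perp\dd Y\\
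&-\frac{bW+W'}{X}+\frac{c_0W}{X^2}+\bO_3,
\end{split}
\end{equation}
where $c_0=4-3\sqrt3/\pi$ and $|\partial_X^la|\le CX^{-1-l}e^{-|Y|}$ for $l\le2$.
To see this, let $\lambda=X^4/m=1+O(Y^2/X^2)$ and $v=2XU+g'+b$. For $|Y|\le X$,
\[
\psi_{0,Y}=v-b-\frac{3\sqrt3}{\pi}\frac X{|Z|^2},\qquad\Delta\psi_0=v_Y,
\]
and $v$ decays exponentially in $Y$. Up to $\bO_3$, the terms of
$X^3\int(\mathbf j'\phi)_1\dd Y$ which contain $v$ are
\[
\frac1X\int\lambda\,(v\Delta\tilde\phi+v_Y\tilde\phi_Y)\dd Y
=\int\frac{\lambda v}X\,\tilde\phi_{XX}\dd Y-\int\frac{\lambda_Yv}X\,\tilde\phi_Y\dd Y .
\]
The first integral is $2d''+\int a\tilde\phi_{XX}\dd Y$, with $a=\lambda v/X-2U$.
In the second, $-\lambda_Yv/X=8YU/X^2+O(X^{-3}e^{-|Y|})$, and
\[
\int YU\tilde\phi_Y\dd Y=-\frac d2-\int(YU)'\phi^\perp\dd Y .
\]
The rest of $\psi_{0,Y}$ contributes $-bW/X-\frac{3\sqrt3}\pi W/X^2+\bO_3$, and the
term $-\partial_X(w/m)$ contributes $-W'/X+4W/X^2+\bO_3$. This proves
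\eqref{Jexp}. In particular,
\begin{equation}\label{mu-1}
\mu_{-1}=2d''-\tfrac43\kappa d+\bO_1=J+\bO_1 .
\end{equation}

\medskip\noindent\textbf{Step 4: the moments.} Let $I=(R_0+1,4ML)$, on which
$\tau=1$. We claim that $\mu_n\to0$ in $L^2(I)$ for every $n\ge-1$. Set
\[
a_n=\chi_n''-2(t\chi_n)'+(8-2s_n)U\chi_n .
\]
This function is bounded, and $a_n'=O(e^{-|Y|})$. For $n\geq0$, the function
$p=\chi_n'$ satisfies Legendre's equation $p''=-n(n+1)Up$. Therefore
\begin{align*}
a_n''-6(U'\chi_n)'+2s_nU''\chi_n
&=\bigl(p''-2(tp)'+6Up\bigr)'-2s_n(2U'p+Up')\\
&=\bigl(2-n(n+1)-2s_n\bigr)(2U'p+Up')=0 .
\end{align*}
The left side also vanishes for $n=-1$, since then $p=0$. In all cases
$(3-s_n)\int\chi_nU^2\dd Y=0$. Integrating by parts in $Y$, we obtain
\[
\int\rho\,\chi_n(\cP\phi-3\kappa d\,U^2)\dd Y
=s_n\mu_n+\int(a_nw+a_n'\phi_Y)\dd Y+\bO_1 .
\]
Let $K$ be large and $\rho_K=\rho_0(Y/K)$. Inserting $\rho_K$ in the last integral
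changes it by at most $C_ne^{-K}$ in $L^2(\mathrm dX)$. For $X>2K$,
\[
\int\rho_K(a_nw+a_n'\phi_Y)\dd Y=\frac{\mathrm d}{\mathrm dX}\int\rho_Ka_n\phi_X\dd Y
-\int\rho_K'a_n\phi_Y\dd Y,
\]
and the last term has norm at most $C_nK^{-1/2}$. So testing \eqref{LL} with
$\rho\chi_n$ gives
\[
X\mu_n'+(\nu-s_n)\mu_n=e_1'+e_0\quad\text{on }I,\qquad
e_1=\bO_0,\quad\|e_0\|\le C_nK^{-1/2}+o(1).
\]
The function $\mu=\mu_n-e_1/X$ differs from $\mu_n$ by $o(1)$ in $L^2$, and
\begin{equation}\label{scalar}
X\mu'+(\nu-s_n)\mu=e,\qquad\|e\|\le C_nK^{-1/2}+o(1).
\end{equation}
For $X_0<X_1$ in $I$ it follows that
\begin{equation}\label{scalar2}
\tfrac12X\mu^2\Big|_{X_0}^{X_1}+\int_{X_0}^{X_1}\bigl(\nu-s_n-\tfrac12\bigr)\mu^2
=\int_{X_0}^{X_1}e\mu .
\end{equation}

If $n\ge2$, then $s_n\le-2$. We choose $X_0\in(R_0+1,R_0+2)$ with $\mu(X_0)\to0$,
and \eqref{scalar2} gives $\|\mu\|\le\|e\|+o(1)$.

If $n\le1$, then $s_n\ge0$. For $L=\infty$ we let $X_1\to\infty$ along a sequence
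on which $X\mu^2\to0$, and get $\|\mu\|\le2\|e\|$. For $L<\infty$ there is
$X_1\in[L,2L]$ with $X_1\mu(X_1)^2\to0$. This follows from \eqref{three} when
$n=0,1$. When $n=-1$ it follows from \eqref{mu-1}, because $J=J_G=0$ on $[L,2L]$.
Then \eqref{scalar2} gives $\|\mu\|_{L^2(R_0+1,X_1)}\le2\|e\|+o(1)$. Integrating
\eqref{scalar} forward from $X_1$ gives
$\|\mu\|_{L^2(X_1,4ML)}\le C_M\|e\|+o(1)$, with $C_M$ independent of $L$ and $K$.

Since $K$ is arbitrary, the claim follows.

\medskip\noindent\textbf{Step 5: the profile of the jet.} We claim that
\begin{equation}\label{profile}
[\mathbf 1_{X<3ML}\,\phi^\perp]\to0,\qquad\|d\|_{L^2(2L,3ML)}\to0 .
\end{equation}
Let $h=\cH\phi^\perp=(-\Delta+4-6U)\tilde\phi+\frac34d''U$. Then $\|h_Y\|\le C$,
$\int Uh\dd Y=0$, and
\[
\int U\chi_nh\dd Y=-\tfrac12\mu_n+\bO_1\qquad(n\ge0).
\]
The $Y$ derivative of a polynomial in $t$ is again a polynomial in $t$. Hence every
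such polynomial is a finite combination of the $\chi_n$, $n\ge-1$. As
$\mathrm dt=U\dd Y$, Step 4 shows that each Legendre coefficient of $h$, regarded
as a function of $t\in(-1,1)$, tends to zero in $L^2(I)$. Moreover
$\int h_Y^2\dd Y=\int(1-t^2)h_t^2\dd t$, so the terms of degree at least $n$
contribute at most $C/n^2$ to $[h]^2$. Thus $[\mathbf 1_Ih]\to0$.

We apply Lemma \ref{lem_ray} to $\zeta\phi^\perp$, where
$\zeta=\beta(X-R_0-1)\beta(4-X/(ML))$. The commutator of $\cH$ and $\zeta$
contributes $o(1)$, and we obtain the first part of \eqref{profile}. If $L=\infty$,
we replace $ML$ by a number which tends to infinity. Finally,
$2d''-\frac43d\to0$ in $L^2(L,4ML)$ by \eqref{mu-1}. Multiplying by $d$ times a
cutoff on the scale $L$ gives the second part.

\medskip\noindent\textbf{Step 6: the displacement of the jet.} We claim that
\begin{equation}\label{displacement}
\|d\|_{L^2(R_0,2L)}\le CN^{-1/8}+o(1).
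\end{equation}
Let $\zeta$ be supported in $(R_0+1,3L)$ and equal to $1$ on $[R_0+2,2L]$, with
$|X\zeta'|+|X^2\zeta''|\le C$. By \eqref{profile}, the $L^2$ norm of $d$ on the
support of $\zeta'$ tends to zero. If $L=\infty$, we replace $L$ in the definition
of $\zeta$ by a number $R_j$ so large that $\|d\|_{L^2(R_j,\infty)}\to0$. Let
\[
\cM=\frac{\mathrm d^2}{\mathrm dX^2}-\frac2{X^2}-\frac23\kappa_0(X/L),
\]
and solve $\cM\eta=\zeta d$ on a bounded interval $(1,R)$ which contains the support
of $\zeta$, with $\eta=0$ at both ends. Multiplying by $-\eta/X^2$ gives
\[
\|\eta'/X\|^2-\|\eta/X^2\|^2\le\|\zeta d\|\,\|\eta/X^2\|,
\]
and $\|\eta/X^2\|\le\frac23\|\eta'/X\|$ by Hardy's inequality. Since $\kappa_0$ is
nonnegative and concave, we also have $\int\kappa_0(X/L)\eta\eta''\le0$, so that
$\|\eta''\|\le\|\zeta d+2\eta/X^2\|$. Altogether,
\begin{equation}\label{eta}
\|\eta''\|+\|\eta'/X\|+\|\eta/X^2\|\le C\|\zeta d\|,
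\end{equation}
and the same bound holds for $\bar\eta=\zeta\eta$. Consequently
\[
\|\zeta d\|^2=\int\zeta d\,\cM\eta=\int\bar\eta\,\cM d+o(1).
\]

On the support of $\zeta$, the first three terms on the right of \eqref{Jexp} are
$2\cM d$. We pair all other terms of \eqref{Jexp} with $\bar\eta$. The pairing with
$J$ tends to zero by \eqref{JG}, since $\|J_G\|_{-2}\to0$. The pairing with $\bO_3$
tends to zero by \eqref{eta}. So does the term containing $a$, after two
integrations by parts, and so does the term containing $\phi^\perp$, by
\eqref{profile}. We are left with
\[
2\|\zeta d\|^2=\int\vartheta W\dd X+o(1),\qquad
\vartheta=\frac{b\bar\eta}X+\vartheta_1,\quad
\vartheta_1=-\Bigl(\frac{\bar\eta}X\Bigr)'-\frac{c_0\bar\eta}{X^2}.
\]
By \eqref{eta},
$\|\vartheta'\|+\|X(\bar\eta/X)''\|+\|X\vartheta_1'\|\le C\|\zeta d\|$.

We now remove the displacement from $\phi$. Let
\[
\phi^\circ=\phi-\tfrac34\,\beta(X-R_0)\,\beta(4-X/L)\,\rho\,d\,U .
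\]
This function satisfies \eqref{bcL} and $\|\phi^\circ\|_\cX\le C$. By
\eqref{layer} and \eqref{profile}, $[\phi^\circ]\le C/N+o(1)$. On the support of
$\vartheta$ we have $W=\int\Delta\phi^\circ\dd Y+\frac32d''+\bO_2$. The last two
terms contribute $o(1)$, since
\[
\Bigl|\int\vartheta d''\Bigr|\le b\,\|d/X\|\,\|X(\bar\eta/X)''\|
+\|d'/X\|\,\|X\vartheta_1'\|\to0 .
\]
Lemma \ref{lem_outer}, applied to $\phi^\circ$, now gives
$\|\zeta d\|^2\le CN^{-1/8}\|\zeta d\|+o(1)$, which is \eqref{displacement}.

\medskip\noindent\textbf{Conclusion.} By \eqref{layer}, \eqref{profile} and
\eqref{displacement}, we have $[\phi]\le CN^{-1/8}+o(1)$. Since $\nu\le N$, and
$\nu=0$ for $X\le3L$, the first two of these estimates also give
$\int\nu U\phi^2\le C/N+o(1)$. In the limit, \eqref{garding} becomes
\[
1\le C\bigl(N^{-1/32}+N^{-1}\bigr),
\]
with $C$ independent of $N$. This is false for large $N$, and Proposition
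\ref{prop_key} is proved.

\begin{thebibliography}{99}

\bibitem{Arnold} V.~I. Arnold, Conditions for nonlinear stability of stationary
plane curvilinear flows of an ideal fluid, \emph{Dokl. Akad. Nauk SSSR} 162
(1965).

\bibitem{Bickley} W.~G. Bickley, The plane jet, \emph{Philos. Mag.} 23 (1937).

\bibitem{FS} R.~Finn and D.~R. Smith, On the stationary solutions of the
Navier--Stokes equations in two dimensions, \emph{Arch. Rational Mech. Anal.} 25
(1967).

\bibitem{Galdi} G.~P. Galdi, Stationary Navier--Stokes problem in a
two-dimensional exterior domain, in \emph{Handbook of Differential Equations:
Stationary Partial Differential Equations}, Vol.~I, North-Holland, 2004.

\bibitem{Guillod} J.~Guillod, Steady solutions of the Navier--Stokes equations in
the plane, arXiv:1511.03938.

\bibitem{GKR} J.~Guillod, M.~Korobkov and X.~Ren, Existence and uniqueness for
plane stationary Navier--Stokes equations with compactly supported force,
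\emph{Comm. Math. Phys.} 397 (2023).

\bibitem{GW} J.~Guillod and P.~Wittwer, Asymptotic behaviour of solutions to the
stationary Navier--Stokes equations in two-dimensional exterior domains with zero
velocity at infinity, \emph{Math. Models Methods Appl. Sci.} 25 (2015).

\bibitem{GI} Y.~Guo and S.~Iyer, Validity of steady Prandtl layer expansions,
\emph{Comm. Pure Appl. Math.} 76 (2023).

\bibitem{GH} Z.~Guo and M.~Hillairet, Extension of Hamel paradox for the 2D
exterior Navier--Stokes problem, arXiv:2412.17399.

\bibitem{Higaki} M.~Higaki, Existence of planar non-symmetric stationary flows
with large flux in an exterior disk, \emph{J. Differential Equations} 360 (2023).

\bibitem{HW} M.~Hillairet and P.~Wittwer, On the existence of solutions to the
planar exterior Navier Stokes system, \emph{J. Differential Equations} 255 (2013);
arXiv:1207.3779.

\bibitem{IM} S.~Iyer and N.~Masmoudi, Global-in-$x$ stability of steady Prandtl
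expansions for 2D Navier--Stokes flows, arXiv:2008.12347.

\bibitem{JK} D.~Jerison and C.~Kenig, The Neumann problem on Lipschitz domains,
\emph{Bull. Amer. Math. Soc.} 4 (1981).

\bibitem{Kenig} C.~Kenig, \emph{Harmonic Analysis Techniques for Second Order
Elliptic Boundary Value Problems}, CBMS Regional Conference Series 83, Amer. Math.
Soc., 1994.

\bibitem{KPR} M.~Korobkov, K.~Pileckas and R.~Russo, On convergence of arbitrary
$D$-solution of steady Navier--Stokes system in 2D exterior domains, \emph{Arch.
Ration. Mech. Anal.} 233 (2019).

\bibitem{KS} A.~Korolev and V.~\v{S}ver\'ak, On the large-distance asymptotics of
steady state solutions of the Navier--Stokes equations in 3D exterior domains,
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 28 (2011).

\bibitem{Leray} J.~Leray, \'Etude de diverses \'equations int\'egrales non
lin\'eaires et de quelques probl\`emes que pose l'hydrodynamique, \emph{J. Math.
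Pures Appl.} 12 (1933).

\bibitem{LP} Z.~Li and X.~Pan, Existence of the planar stationary flow in the
presence of interior sources and sinks in an exterior domain, arXiv:2412.18474.

\bibitem{MW} N.~Masmoudi and T.~K. Wong, Local-in-time existence and uniqueness of
solutions to the Prandtl equations by energy methods, \emph{Comm. Pure Appl. Math.}
68 (2015).

\bibitem{OZ} J.~H. Ortega and E.~Zuazua, Generic simplicity of the eigenvalues of
the Stokes system in two space dimensions, \emph{Adv. Differential Equations} 6
(2001).

\bibitem{PR} K.~Pileckas and R.~Russo, On the existence of vanishing at infinity
symmetric solutions to the plane stationary exterior Navier--Stokes problem,
\emph{Math. Ann.} 352 (2012).

\bibitem{ST} J.-C. Saut and R.~Temam, Generic properties of nonlinear boundary
value problems, \emph{Comm. Partial Differential Equations} 4 (1979).

\bibitem{Schlichting} H.~Schlichting, Laminare Strahlausbreitung, \emph{Z. Angew.
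Math. Mech.} 13 (1933).

\end{thebibliography}

\end{document}
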